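\documentclass[draftcls,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,cite}

\newtheorem{Definition}{Definition}
\newtheorem{Lemma}{Lemma}
\newtheorem{Corollary}[Lemma]{Corollary}
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Theorem}{Theorem}
\newtheorem{Remark}{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\dfree}{d_{\mathrm{free}}}
\newcommand{\dtb}{d_{\mathrm{tb}}}

\begin{document}
\title{Explicit Time-Invariant Convolutional Codes with Linear Free Distance}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper studies the explicit construction of binary time-invariant convolutional codes with a fixed number $k$ of inputs and a fixed number $c$ of outputs. Counting arguments from the 1960s show that the free distance of such a code can grow linearly with the constraint length $N$. In 1973, Justesen obtained linear growth explicitly by letting the encoder vary with time, whereas time-invariant codes derived from BCH codes guarantee order $N/\log N$. Our main result is a deterministic polynomial-time construction of time-invariant codes with free distance $\Omega(N)$ for every $c\ge k+2$, together with a polynomial-time decoder for $\Omega(N)$ errors. At rate $1/3$ the free distance is at least $N/30$. The proof uses two ideas that have analogues in the polar coding scheme of Fong and Tan for the additive white Gaussian noise (AWGN) channel: (i) Coding is performed over an alphabet whose size grows polynomially with $N$; (ii) About $\log N$ binary codes, all obeying one guarantee with the same constant, are superposed and decoded successively.

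In addition, we obtain explicit asymptotically good codes in the rate-$1/3$ Wozencraft ensemble and explicit double circulant codes with distance $\Omega(N/\log N)$. We also show that tail-biting versions of our codes approach the capacity of the binary-input AWGN channel with polynomial-time decoding and error probability $2^{-\Omega(N)}$.
\end{abstract}

\section{Introduction}
\subsection{Time-Invariant Convolutional Codes}
This paper concerns the classical binary convolutional code~\cite{Elias55}, whose encoder is a linear filter with taps that do not change over time. Write $k$ input streams as a row vector $a(X)$ of binary polynomials. A systematic encoder with $c$ outputs and constraint length $N$ transmits
\begin{equation}
\big(a(X),\,a(X)G(X)\big), \label{eqEncoder}
\end{equation}
where $G(X)$ is a $k\times(c-k)$ matrix of binary polynomials of degree less than $N$. The free distance $\dfree$ is the least Hamming weight of~\eqref{eqEncoder} over all nonzero inputs, of any length. It never exceeds $cN$. A sequence of encoders with fixed $k$ and $c$ is \emph{asymptotically good} if $N\to\infty$ and $\dfree=\Omega(N)$.

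Asymptotically good sequences exist by Gilbert-type arguments~\cite{WR61,Massey63,Costello74}, but the corresponding searches take time exponential in $N$. We ask for an \emph{explicit} sequence, i.e., one computed by a deterministic algorithm in time polynomial in $N$. At rate $1/3$, the task is to produce two polynomials $G_1$ and $G_2$ of degree less than $N$ such that
\begin{equation}
\wt(a)+\wt(aG_1)+\wt(aG_2)\ge\delta N\qquad\text{for every nonzero }a\in\F_2[X], \label{eqGoal}
\end{equation}
where $\delta>0$ does not depend on $N$.

\subsection{Explicit Constructions}
Justesen solved the analogous problem for block codes in 1972~\cite{Justesen72}. A year later he constructed asymptotically good \emph{time-varying} convolutional codes~\cite{Justesen73}. Time-invariant codes can be derived from cyclic codes~\cite{Justesen73,MCJ73}, and for fixed $k$ and $c$ the BCH bound then gives $\dfree=\Omega(N/\log N)$. Linear growth is also available if the field size or the number of outputs may grow with $N$. More recently, Sukhavasi and Hassibi~\cite{SH11} showed that random time-invariant codes have a linear distance profile with high probability. In 2026, Dittmer and Ostrovsky~\cite{DO26} and Wang~\cite{Wang26} constructed explicit asymptotically good tree codes, whose encoders are allowed to depend on time. To our knowledge, no explicit asymptotically good sequence of binary time-invariant codes has been given for any fixed $k$ and $c$.

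The same difficulty appears for block codes defined by a fixed number of circulant matrices or field elements. Random double circulant codes~\cite{Kasami74} and random members of the Wozencraft ensemble~\cite{Massey63} are asymptotically good. The best explicit results that we know of for these families guarantee a distance of the order of the square root of the length. They are due to Guruswami and Li~\cite{GL23}, and efficient decoders were given by Dubin, Oz and Ron-Zewi~\cite{DOR25}.

In this paper, we construct explicit asymptotically good time-invariant codes whenever $c\ge k+2$. In particular, we achieve~\eqref{eqGoal} with $\delta=1/30$. Our construction resembles the scheme of Fong and Tan~\cite{FT17} for the additive white Gaussian noise (AWGN) channel, which builds on~\cite{AB11,AT12}. They use a constellation with as many points as the blocklength, and they superpose logarithmically many binary codes that are decoded one after another. The number of levels can grow because every level obeys the same bound with the same constant. We do not use polarization, and our architecture is as follows. (i) We code over an alphabet of size polynomial in $N$, whose symbols are represented by $O(\log N)$ equally spaced bits. The alphabet is large enough to support a shift-invariant algebraic code and small enough for exhaustive search. (ii) We superpose $1+\log_3N$ such codes, one for each irreducible factor of $X^N-1$, and we decode them by successive cancellation. Each level has the same relative distance guarantee, and the superposition inherits it without loss.

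Several ingredients are classical. Multilevel coding is due to Imai and Hirakawa~\cite{IH77} and, in the form of generalized concatenation, to Blokh and Zyablov~\cite{BZ74}. Searching for a short inner code is Forney's idea~\cite{Forney66}. The closest earlier technique is that of Berlekamp and Justesen~\cite{BJ74}, who concatenate codes along a subgroup so that cyclic symmetry survives. A cyclic code can be made to vanish modulo any inconvenient factor of $X^N-1$. A code of the form~\eqref{eqEncoder} cannot, which is why we need a level for every factor. Our outer codes are algebraic geometry codes in the sense of Goppa~\cite{Goppa81}. They use translations on an elliptic curve in place of missing roots of unity, a device known from, e.g.,~\cite{CL09}.

In addition, we consider random noise. We show that tail-biting versions of our codes, with $k$ and $c$ fixed, achieve every rate below the capacity of the binary-input AWGN channel. The error probability is exponentially small in $N$, and the decoding time is polynomial in $N$.

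\subsection{Paper Outline}
The next subsection fixes notation. Section~\ref{secBackground} defines the codes under study and collects the existing results that we use. Section~\ref{secLevel} formulates and solves the design problem for a single level. Section~\ref{secSuper} analyzes the superposition of the levels. Section~\ref{secMain} proves the main result and derives consequences for block codes. Section~\ref{secAWGN} treats random noise, and Section~\ref{secConclusion} discusses what remains open. Three supporting proofs appear in the appendices.

\subsection{Notation}
Logarithms have base $2$ unless another base is shown, and $h_2$ is the binary entropy function. The weight $\wt(\cdot)$ of a polynomial is its number of nonzero coefficients, and the weight of a tuple is the sum of the weights of its entries. A residue class modulo a polynomial is identified with its representative of least degree. Constants in $O(\cdot)$, $\Omega(\cdot)$ and $\mathrm{poly}(\cdot)$ may depend on $k$ and $c$, and in Section~\ref{secAWGN} also on the channel and the rate.

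For $n$ a power of $3$, let
\begin{equation}
\Phi_1(X)\triangleq X-1,\qquad \Phi_n(X)\triangleq X^{2n/3}+X^{n/3}+1\quad(n\ge3).
\end{equation}
These cyclotomic polynomials are irreducible over $\F_2$, because $2$ is a primitive root modulo every power of $3$. For $N$ a power of $3$,
\begin{equation}
X^N-1=\prod_{n\mid N}\Phi_n(X). \label{eqFactor}
\end{equation}
We write $\cR_n\triangleq\F_2[X]/(X^n-1)$ and $\K_n\triangleq\F_2[X]/(\Phi_n)$. For $n\ge3$, $\K_n$ is a field with $2^{2n/3}$ elements.

\section{Background: Convolutional Codes, Elliptic Curves and Existing Results}\label{secBackground}
\subsection{Convolutional Codes and Tail-Biting Codes}
\begin{Definition}\label{defEncoder}
A \emph{$(k,c,N)$-encoder} is a $k\times(c-k)$ matrix $G$ over $\F_2[X]$ whose entries have degree less than $N$. It defines the following two codes of rate $k/c$:
\begin{enumerate}
\item The \emph{convolutional code} $\{(a,aG):a\in\F_2[X]^k\}$, whose least nonzero weight is denoted by $\dfree(G)$.
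\item The \emph{tail-biting code} $\{(a,aG):a\in\cR_N^k\}\subseteq\cR_N^c$, whose least nonzero weight is denoted by $\dtb(G)$.
\end{enumerate}
\end{Definition}

The encoder is systematic, hence noncatastrophic, and inputs of infinite weight do not affect the free distance. The tail-biting code is a quasi-cyclic block code of length $cN$ and index $c$. The next lemma passes from the tail-biting code to the convolutional code. Its distance statement is known~\cite{MCJ73,Tanner87}. Appendix~\ref{appFold} gives a proof that also covers decoding.

\begin{Lemma}\label{lemFold}
Every $(k,c,N)$-encoder satisfies $\dfree(G)\ge\dtb(G)$. Suppose that the tail-biting code has a $\mathrm{poly}(N)$-time decoder that corrects fewer than $t$ errors. Then fewer than $t$ errors in a convolutional codeword can be corrected in time $\mathrm{poly}(N,L)$, where $L$ bounds the degrees of the transmitted and received polynomials.
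\end{Lemma}

\subsection{Elliptic Curves over Fields of Characteristic Two}
Let $E$ be an elliptic curve in Weierstrass form over a finite field $\F$, with coordinate functions $x,y$ and neutral element $O$. We use the following standard facts~\cite[Ch.~II and III]{Silverman}.
\begin{enumerate}
\item A nonzero rational function on $E$ has as many zeros as poles, counted with multiplicity.
\item For $T\in E(\F)$, the function $Q\mapsto x(Q-T)$ is defined over $\F$. It has a double pole at $T$ and no other pole.
\item For $d\ge1$, the functions whose only pole is at $O$ and has order at most $d$ form a $d$-dimensional space $L(dO)$. The monomials $x^iy^j$ with $i\ge0$, $j\in\{0,1\}$ and $2i+3j\le d$ are a basis.
\end{enumerate}
We also need the following special case of the classification of the groups $E(\F)$.

\begin{Lemma}[\cite{Waterhouse69,Ruck87}]\label{lemCurve}
Let $\F$ have characteristic $2$ and $q$ elements, and let $t$ be an odd integer with $|t|\le2\sqrt q$. Then there is an elliptic curve $E$ over $\F$ such that $E(\F)$ is cyclic of order $q+1-t$.
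\end{Lemma}

\section{Problem Formulation of a Single Level and New Distance Results}\label{secLevel}
By~\eqref{eqFactor} and the Chinese remainder theorem, choosing an encoder is the same as choosing its residue modulo each $\Phi_n$ with $n\mid N$. This section designs one residue.

\subsection{Level Codes}
\begin{Definition}\label{defLevel}
Let $n$ be a power of $3$. An \emph{$(n,\delta,\rho)$-level code} is a set
\begin{equation}
\cL_n=\{(a,aG_n):a\in\K_n^k\},\qquad G_n\in\K_n^{k\times(c-k)}, \label{eqSystematic}
\end{equation}
together with a decoder, such that the following hold for every $u\in\cR_n^c$ with $u\bmod\Phi_n\in\cL_n$:
\begin{enumerate}
\item If $u\bmod\Phi_n\ne0$, then $\wt(u)\ge\delta n$.
\item For every $e\in\cR_n^c$ with $\wt(e)<2\rho n$, the decoder maps $u+e$ to $u\bmod\Phi_n$.
\end{enumerate}
\end{Definition}

\begin{Remark}\label{remTrivial}
Definition~\ref{defLevel} places no restriction on the residues of $u$ modulo the other factors of $X^n-1$. They act as interference from the levels that have not been decoded yet. For $n=1$, the choice $G_1=0$ gives a $(1,\delta,\rho)$-level code whenever $\delta\le1$ and $\rho\le1/2$.
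\end{Remark}

\subsection{Shift-Invariant Codes over a Growing Alphabet}
The following lemma provides circulant codes of any odd length over any sufficiently large field of characteristic $2$. It does not require $n$ to divide $q-1$.

\begin{Lemma}\label{lemOuter}
Let $n\ge3$ be odd, and let $\F$ be a field of characteristic $2$ with $q\ge(k+1)n^2$ elements. In time $\mathrm{poly}(q)$ we can find $f_1,\dots,f_k\in\F[X]/(X^n-1)$ such that the code consisting of all words
\begin{equation}
(a,b),\qquad a\in\big(\F[X]/(X^n-1)\big)^k,\qquad b=\sum_{s=1}^ka_sf_s, \label{eqOuter}
\end{equation}
has the following properties:
\begin{enumerate}
\item Every nonzero codeword satisfies $2\wt(a)+\wt(b)\ge n$.
\item Fewer than $n/6$ symbol errors can be corrected in time $\mathrm{poly}(q)$.
\end{enumerate}
\end{Lemma}
\begin{IEEEproof}
Let $\Lambda$ be the multiple of $2n$ in $\{q+1,\dots,q+2n\}$. Then $t=q+1-\Lambda$ is odd and $|t|<2n\le2\sqrt q$. By Lemma~\ref{lemCurve}, some curve $E$ has a cyclic group of points of order $\Lambda$. We find $E$ and a generator $\Gamma$ by examining all $q^5$ Weierstrass equations. Define
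\begin{equation}
P\triangleq(\Lambda/n)\Gamma,\qquad T_s\triangleq(s+1)\Gamma\quad(0\le s\le k).
\end{equation}
The point $P$ has order $n$. Since $\Lambda/n>k+1$, the points $T_0,\dots,T_k$ lie in distinct nonzero cosets of $\langle P\rangle$. We may therefore define
\begin{equation}
f_s(X)\triangleq\sum_{j=0}^{n-1}x(T_0-T_s+jP)\,X^j,\qquad1\le s\le k.
\end{equation}
To an input with entries $a_s=\sum_ia_{s,i}X^i$, associate the rational function
\begin{equation}
\varphi_a(Q)\triangleq\sum_{s=1}^k\sum_{i=0}^{n-1}a_{s,i}\,x(Q-T_s-iP). \label{eqPhi}
\end{equation}
Let $Q_j\triangleq T_0+jP$. Comparing~\eqref{eqOuter} with~\eqref{eqPhi}, we see that the coefficient of $X^j$ in $b$ is $\varphi_a(Q_j)$. The $kn$ points $T_s+iP$ are distinct, so $\varphi_a$ has exactly $\wt(a)$ double poles and no other pole. If $a\ne0$, it follows that $\varphi_a$ is nonzero and has at most $2\wt(a)$ zeros. Hence $\wt(b)\ge n-2\wt(a)$, which is the first property. The second is proved in Appendix~\ref{appOuter}.
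\end{IEEEproof}

We next locate such an alphabet inside $\K_n$.

\begin{Definition}\label{defAdmissible}
Let $n\ge3$ be a power of $3$. A power $\ell$ of $3$ with $3\le\ell\le n$ is \emph{admissible for $n$} if $\ell=n$ or $2^{2\ell/3}\ge(k+1)n^2$.
\end{Definition}

The smallest admissible value satisfies
\begin{equation}
\ell\le\tfrac92\log\big((k+1)n^2\big). \label{eqEll}
\end{equation}
Fix an admissible $\ell$ and set $M\triangleq n/\ell$. Let $\F\triangleq\K_\ell$, written in a new variable $Z$, and let $\zeta\in\F$ be the class of $Z$, so that $\zeta^\ell=1$. Every $u\in\cR_n^c$ can be written uniquely as
\begin{equation}
u(X)=\sum_{j=0}^{M-1}X^ju^{(j)}(X^M),\qquad u^{(j)}\in\cR_\ell^c. \label{eqColumns}
\end{equation}
We call the $u^{(j)}$ the \emph{binary columns} of $u$. They partition the $cn$ bits of $u$ into $M$ groups of $c\ell$ bits. Since $\Phi_n(X)=\Phi_\ell(X^M)$, we have
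\begin{equation}
\K_n=\F[X]/(X^M-\zeta). \label{eqTower}
\end{equation}
Thus every $w\in\K_n^c$ is uniquely of the form $\sum_{j<M}w^{(j)}X^j$ with $w^{(j)}\in\F^c$. We call the $w^{(j)}$ the \emph{columns} of $w$, and we write $\wt_\F$ for the number of nonzero $\F$-symbols in this representation. The two kinds of columns are related by
\begin{equation}
(u\bmod\Phi_n)^{(j)}=u^{(j)}\bmod\Phi_\ell. \label{eqColumnRelation}
\end{equation}

\begin{Proposition}\label{propTwist}
In time $\mathrm{poly}(n,2^\ell)$ we can find $f_1,\dots,f_k\in\K_n$ such that the code $\{(a,b):a\in\K_n^k,\ b=\sum_sa_sf_s\}$ has the following properties:
\begin{enumerate}
\item Every nonzero codeword satisfies $2\wt_\F(a)+\wt_\F(b)\ge M$.
\item Errors in fewer than $M/6$ of the $\F$-symbols can be corrected in time $\mathrm{poly}(n,2^\ell)$.
\end{enumerate}
\end{Proposition}
\begin{IEEEproof}
If $M=1$, take every $f_s=0$. Otherwise $|\F|\ge(k+1)n^2$, and we reduce the polynomials of Lemma~\ref{lemOuter} modulo $X^M-\zeta$. Let
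\begin{equation}
\psi(X)\triangleq\sum_{i=0}^{\ell-1}\zeta^{\ell-1-i}X^{Mi},\qquad\text{so that}\qquad(X^M-\zeta)\psi(X)=X^n-1.
\end{equation}
Multiplication by $\psi$ is an injective homomorphism of $\F[X]$-modules from~\eqref{eqTower} to $\F[X]/(X^n-1)$. It therefore sends our codewords to codewords of~\eqref{eqOuter}. It also multiplies the number of nonzero $\F$-symbols of any word by exactly $\ell$, because it places $\ell$ nonzero scalar multiples of the word side by side. Both properties now follow from Lemma~\ref{lemOuter} and $n=\ell M$.
\end{IEEEproof}

\subsection{Level Codes with Universal Constants}
Assume that $c\ge k+2$. Fix a rational number $\alpha\in(0,1)$ such that
\begin{equation}
c\,h_2(\alpha/c)<2/3, \label{eqAlpha}
\end{equation}
and define
\begin{equation}
\delta^*\triangleq\frac{\alpha}{2k+1},\qquad\rho^*\triangleq\frac{\alpha}{24(k+1)}. \label{eqConstants}
\end{equation}

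\begin{Definition}\label{defGood}
For a $(k+1)\times(c-k-1)$ matrix $B$ over $\K_\ell$, let $\cD(B)\triangleq\{(z,zB):z\in\K_\ell^{k+1}\}$. We call $B$ \emph{good} if $\wt(v)>\alpha\ell$ for every $v\in\cR_\ell^c$ with $v\bmod\Phi_\ell\in\cD(B)\setminus\{0\}$.
\end{Definition}

\begin{Lemma}\label{lemInner}
A uniformly random $B$ fails to be good with probability at most $2^{-(2/3-c\,h_2(\alpha/c))\ell}<1$. A good $B$ can be found in time $2^{O(\ell)}$.
\end{Lemma}
\begin{IEEEproof}
Consider a nonzero vector $(z,z')\in\K_\ell^{k+1}\times\K_\ell^{c-k-1}$. If $z=0$, the vector is not in $\cD(B)$. If $z\ne0$, then $zB$ is uniformly distributed. In either case,
\begin{equation}
\mathbb P\{(z,z')\in\cD(B)\}\le2^{-(c-k-1)\deg\Phi_\ell}\le2^{-2\ell/3}. \label{eqCollision}
\end{equation}
At most $2^{c\ell h_2(\alpha/c)}$ words of $\cR_\ell^c$ have weight at most $\alpha\ell$, so the union bound gives the first claim. For the second, there are $2^{O(\ell)}$ matrices, and each is tested by enumerating $\cR_\ell^c$.
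\end{IEEEproof}

Given the elements $f_s$ of Proposition~\ref{propTwist} and a good matrix $B$, define
\begin{equation}
\cL_n\triangleq\bigg\{w=(w_1,\dots,w_c)\in\K_n^c\ :\ w_{k+1}=\sum_{s=1}^kw_sf_s\ \text{ and }\ w^{(j)}\in\cD(B)\text{ for all }j\bigg\}. \label{eqLevel}
\end{equation}

\begin{Proposition}\label{propLevel}
For every admissible $\ell$ and every good $B$, the set~\eqref{eqLevel} is an $(n,\delta^*,\rho^*)$-level code. Moreover, any $w\in\cL_n$ can be recovered from estimates of its columns if fewer than $M/(6(k+1))$ of the estimates are wrong. Both decoders run in time $\mathrm{poly}(n,2^\ell)$.
\end{Proposition}
\begin{IEEEproof}
The entries of $B$ lie in the subfield $\F$ of $\K_n$. The condition on the columns is therefore equivalent to $(w_{k+2},\dots,w_c)=(w_1,\dots,w_{k+1})B$, so $\cL_n$ has the form~\eqref{eqSystematic}.

Each column contains $k+1$ of the $\F$-symbols of $(w_1,\dots,w_{k+1})$. Fewer than $M/(6(k+1))$ wrong columns thus cause fewer than $M/6$ symbol errors, and Proposition~\ref{propTwist} recovers $w$.

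Now let $u\in\cR_n^c$ with $w\triangleq u\bmod\Phi_n\in\cL_n$. Suppose that $w\ne0$. A column contributes at most $2k+1$ to $2\wt_\F(w_1,\dots,w_k)+\wt_\F(w_{k+1})$. By Proposition~\ref{propTwist}, at least $M/(2k+1)$ columns of $w$ are nonzero. By~\eqref{eqColumnRelation} and Definition~\ref{defGood}, each corresponding binary column of $u$ has weight greater than $\alpha\ell$. Hence
\begin{equation}
\wt(u)\ge\frac{M}{2k+1}\cdot\alpha\ell=\delta^*n.
\end{equation}

Finally, suppose that we receive $u+e$ with $\wt(e)<2\rho^*n$. For each $j$, find a word $v$ nearest to $(u+e)^{(j)}$ among those with $v\bmod\Phi_\ell\in\cD(B)$, and estimate $w^{(j)}$ by $v\bmod\Phi_\ell$. If $\wt(e^{(j)})\le\alpha\ell/2$, then $\wt(v-u^{(j)})\le\alpha\ell$. Since $B$ is good, this forces $v\equiv u^{(j)}\pmod{\Phi_\ell}$, and the estimate is correct. The number of wrong estimates is therefore less than
\begin{equation}
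\frac{2\rho^*n}{\alpha\ell/2}=\frac{M}{6(k+1)},
\end{equation}
and we can recover $w$.
\end{IEEEproof}

\section{Superposition of Level Codes and Successive Cancellation}\label{secSuper}
\begin{Definition}\label{defSuper}
Let $N$ be a power of $3$, and suppose that a level code with matrix $G_n$ is given for each $n\mid N$. Their \emph{superposition} is the unique $(k,c,N)$-encoder $G$ with $G\equiv G_n\pmod{\Phi_n}$ for all $n\mid N$.
\end{Definition}

The tail-biting code of $G$ consists of all $u\in\cR_N^c$ such that $u\bmod\Phi_n\in\cL_n$ for every $n\mid N$. Each codeword is a sum
\begin{equation}
u=\sum_{n\mid N}u_{[n]}
\end{equation}
of $1+\log_3N$ binary codewords. Here $u_{[n]}$ is congruent to $u$ modulo $\Phi_n$ and to $0$ modulo the other factors in~\eqref{eqFactor}. The bounds in the next proposition do not depend on the number of summands.

\begin{Proposition}\label{propSuper}
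If $G$ is a superposition of $(n,\delta,\rho)$-level codes, then $\dtb(G)\ge\delta N$. Fewer than $\rho N$ errors in a tail-biting codeword can be corrected with one call to each level decoder and $\mathrm{poly}(N)$ additional time.
\end{Proposition}
\begin{IEEEproof}
For a codeword $u$ and $n\mid N$, let $u_{\le n}\triangleq\sum_{n'\mid n}u_{[n']}$. This word is divisible by
\begin{equation}
\frac{X^N-1}{X^n-1}=1+X^n+\dots+X^{N-n},
\end{equation}
so it consists of $N/n$ repetitions of some $\bar u\in\cR_n^c$. Since $N/n$ is odd, reduction modulo $X^n-1$ gives
\begin{equation}
\bar u=u_{\le n}\bmod(X^n-1)=u\bmod(X^n-1). \label{eqPeriod}
\end{equation}
In particular, $\bar u\bmod\Phi_n=u\bmod\Phi_n\in\cL_n$.

If $u\ne0$, choose the largest $n$ with $u_{[n]}\ne0$. Then $u=u_{\le n}$, and Definition~\ref{defLevel} gives $\wt(u)=(N/n)\wt(\bar u)\ge\delta N$.

To decode $u+e$ with $\wt(e)<\rho N$, treat the levels in the order $n=N,N/3,\dots,1$. When level $n$ is reached, subtract the summands already found, which leaves $u_{\le n}+e$. Estimate each bit of $\bar u$ by a majority vote over its $N/n$ repetitions. A wrong vote requires more than $N/(2n)$ errors, so fewer than $2\rho n$ votes are wrong. The level decoder therefore returns $u\bmod\Phi_n$, which determines $u_{[n]}$.
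\end{IEEEproof}

\section{Free Distance and Main Result}\label{secMain}
\subsection{Asymptotically Good Time-Invariant Codes}
We can now state our main result.

\begin{Theorem}\label{thmMain}
Fix $k\ge1$ and $c\ge k+2$, and let $\delta^*,\rho^*>0$ be as in~\eqref{eqConstants}. There is a deterministic algorithm that, given any power $N$ of $3$, computes in time $\mathrm{poly}(N)$ a $(k,c,N)$-encoder $G$ with
\begin{equation}
\dfree(G)\ge\dtb(G)\ge\delta^*N.
\end{equation}
Fewer than $\rho^*N$ errors can be corrected deterministically in time $\mathrm{poly}(N)$ in the tail-biting code, and in time $\mathrm{poly}(N,L)$ in a convolutional codeword that spans $L$ time slots. For $k=1$ and $c=3$, we may take $\delta^*=1/30$.
\end{Theorem}
\begin{IEEEproof}
For each $n\mid N$ with $n\ge3$, choose the smallest admissible $\ell$. By~\eqref{eqEll}, $2^\ell=\mathrm{poly}(N)$. Proposition~\ref{propTwist}, Lemma~\ref{lemInner} and Proposition~\ref{propLevel} thus give an $(n,\delta^*,\rho^*)$-level code that is constructed and decoded in time $\mathrm{poly}(N)$. Remark~\ref{remTrivial} covers $n=1$. Let $G$ be the superposition of these codes. The claims follow from Proposition~\ref{propSuper} and Lemma~\ref{lemFold}. For $k=1$ and $c=3$, the value $\alpha=1/10$ satisfies~\eqref{eqAlpha} because $3h_2(1/30)<0.64$.
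\end{IEEEproof}

\begin{Remark}
For an arbitrary constraint length $N$, rounding down to a power of $3$ gives $\dfree\ge\delta^*N/3$. Every rational rate in $(0,1)$ can be written as $k/c$ with $c\ge k+2$.
\end{Remark}

\subsection{Consequences for Block Codes}
The first consequence derandomizes two classical ensembles, namely Wozencraft codes~\cite{Massey63} and shortened cyclic codes~\cite{Kasami69}.

\begin{Corollary}\label{corBlock}
Let $N\ge3$ be a power of $3$. The following can be computed deterministically in time $\mathrm{poly}(N)$:
\begin{enumerate}
\item Elements $\theta_1,\theta_2\in\K_N$ such that the Wozencraft code $\{(a,a\theta_1,a\theta_2):a\in\K_N\}$, written in the basis $1,X,X^2,\dots$, has length $2N$, rate $1/3$ and minimum distance at least $N/30$.
\item A polynomial $\gamma\in\F_2[X]$ of degree less than $4N$ such that $\wt(a\gamma)\ge N/30$ for every nonzero $a$ of degree less than $N$.
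\end{enumerate}
\end{Corollary}
\begin{IEEEproof}
Take $k=1$ and $c=3$. The first code is the level code $\cL_N$, and its distance follows by applying Definition~\ref{defLevel} to representatives of least degree. For the second claim, let $\gamma_1$ and $\gamma_2$ be the entries of the encoder in Theorem~\ref{thmMain}, and set $\gamma\triangleq1+X^N\gamma_1+X^{3N}\gamma_2$. The three terms of $a\gamma$ have disjoint supports, so $\wt(a\gamma)=\wt(a)+\wt(a\gamma_1)+\wt(a\gamma_2)\ge N/30$.
\end{IEEEproof}

The second consequence concerns the remaining case $c=k+1$. For $k=1$, the tail-biting code is a double circulant code, and the bound below improves on the order $\sqrt N$ of~\cite{GL23,DOR25}.

\begin{Corollary}\label{corDouble}
Fix $k\ge1$. For every power $N$ of $3$, let $\bar\ell\triangleq\frac92\log((k+1)N^2)$. A $(k,k+1,N)$-encoder with
\begin{equation}
\dtb(G)\ge\frac{N}{2\bar\ell}=\Omega\Big(\frac{N}{\log N}\Big)
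\end{equation}
can be computed deterministically in time $\mathrm{poly}(N)$. Its tail-biting code has a $\mathrm{poly}(N)$-time decoder that corrects fewer than $N/(12\bar\ell)$ errors.
\end{Corollary}
\begin{IEEEproof}
For $n\ge3$, let $\cL_n$ be the code of Proposition~\ref{propTwist} with the smallest admissible $\ell$, so that $M\ge n/\bar\ell$. By~\eqref{eqColumnRelation}, each bit of a word $u\in\cR_n^{k+1}$ affects only one $\F$-symbol of $u\bmod\Phi_n$. Hence $\wt(u)\ge\wt_\F(u\bmod\Phi_n)$ for all $u$. It follows that $\wt(u)\ge M/2$ whenever $u\bmod\Phi_n\in\cL_n\setminus\{0\}$, and that fewer than $M/6$ bit errors can be corrected. Thus $\cL_n$ is an $(n,1/(2\bar\ell),1/(12\bar\ell))$-level code. Remark~\ref{remTrivial} and Proposition~\ref{propSuper} complete the proof.
\end{IEEEproof}

\section{Random Noise Regime}\label{secAWGN}
\subsection{Binary-Input Symmetric Channels}
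Let $W$ be a memoryless channel with input alphabet $\F_2$ and a finite output alphabet, each letter of which can occur. We assume that $W$ is symmetric, i.e., $W(y|1)=W(\bar y|0)$ for some involution $y\mapsto\bar y$. Let $C$ be its capacity. The capacity of the binary-input AWGN channel is approached by symmetric finite quantizations of its output, so it suffices to treat such $W$. The channel is fixed, and we count real arithmetic operations and comparisons at unit cost.

Define the posterior
\begin{equation}
p(v|y)\triangleq\frac{W(y|v)}{W(y|0)+W(y|1)},\qquad v\in\F_2.
\end{equation}
A use of the channel can be generated by drawing a \emph{noise symbol} $\tilde Y\sim W(\cdot|0)$ and applying the involution if the input is $1$. For input $v$ and output $Y$,
\begin{equation}
p(v+w\,|\,Y)=p(w\,|\,\tilde Y)\quad(w\in\F_2),\qquad \mathbb E[-\log p(0|\tilde Y)]=1-C. \label{eqSymmetry}
\end{equation}

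\subsection{A Joint Inner Code for the Top Levels}
Fix a rate $R\in(0,C)$. Choose $k$ and $c$ with $R\le k/c$ and $(k+1)/c<C$, which implies $c\ge k+2$. Let $\tau\triangleq(c-k-1)/c$ and choose $\theta\in(1-C,\tau)$. The Bhattacharyya parameter $\beta\triangleq\sum_y\sqrt{W(y|0)W(y|1)}$ is less than $1$. We can therefore fix integers $r>r_0\ge1$ with
\begin{equation}
c\,\beta^{3^{r_0}}\le\rho^*/2,\qquad\theta(1+3^{r_0-r})<\tau. \label{eqR}
\end{equation}
Given $N$, let $g$ be the smallest power of $3$ with $2^{2g}\ge(k+1)N^2$, and let $\ell\triangleq3^rg=\Theta(\log N)$. Assume that $N>\ell$, and set
\begin{equation}
M\triangleq N/\ell,\qquad n_i\triangleq N/3^i,\qquad\ell_i\triangleq\ell/3^i\qquad(0\le i<r).
\end{equation}
Since $\ell_i\ge3g$, the value $\ell_i$ is admissible for $n_i$. All $r$ of these levels have $M$ columns. Since $\Phi_{n_i}(X)=\Phi_{\ell_i}(X^M)$, the columns of $u\bmod\Phi_{n_i}$ are $u^{(j)}\bmod\Phi_{\ell_i}$, where $u^{(j)}\in\cR_\ell^c$ are the binary columns of $u\in\cR_N^c$. If level $n_i$ uses the matrix $B_i$, then every binary column of a tail-biting codeword lies in the linear code
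\begin{equation}
\cD\triangleq\{v\in\cR_\ell^c:\ v\bmod\Phi_{\ell_i}\in\cD(B_i)\text{ for all }i<r\}.
\end{equation}

\begin{Definition}\label{defPlausible}
Let $y=(y_{s,j})$ be a $c\times\ell$ array of channel outputs. A word $v\in\cR_\ell^c$ with coefficients $v_{s,j}$ is \emph{plausible for $y$} if
\begin{equation}
\prod_{s=1}^c\prod_{j=0}^{t-1}p(v_{s,j}|y_{s,j})\ge2^{-c\theta t}\qquad\text{for every }t\in\{g,2g,\dots,\ell\}. \label{eqPlausible}
\end{equation}
An array $\tilde y$ of noise symbols is \emph{benign} if $0$ is plausible for $\tilde y$, and every $w\in\cD$ that is plausible for $\tilde y$ satisfies $w\bmod\Phi_{\ell_i}=0$ for all $i<r_0$.
\end{Definition}

The proof of the next lemma is a random coding argument and is deferred to Appendix~\ref{appJoint}.

\begin{Lemma}\label{lemJoint}
For all sufficiently large $N$, there are good matrices $B_0,\dots,B_{r-1}$ such that an array of independent noise symbols is benign with probability $1-2^{-\Omega(\ell)}$. Such matrices can be found deterministically in time $\mathrm{poly}(N)$.
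\end{Lemma}

\subsection{Tail-Biting Codes That Approach Capacity}
\begin{Theorem}\label{thmCapacity}
Let $W$ be the binary-input AWGN channel or a symmetric channel as above, and let $R>0$ be less than its capacity. There exist $k$ and $c$ with $k/c\ge R$ such that the following holds. For every sufficiently large power $N$ of $3$, we can compute deterministically in time $\mathrm{poly}(N)$ a $(k,c,N)$-encoder that has the distance and error-correction properties in Theorem~\ref{thmMain}. Its tail-biting code has a $\mathrm{poly}(N)$-time decoder whose error probability on $W$ is $2^{-\Omega(N)}$ for every transmitted codeword.
\end{Theorem}
\begin{IEEEproof}
For the AWGN channel, first fix a symmetric finite quantizer whose capacity exceeds $R$. Build the levels $n_0,\dots,n_{r-1}$ from the values $\ell_i$ and the matrices of Lemma~\ref{lemJoint}, and build the other levels as in Theorem~\ref{thmMain}. Proposition~\ref{propLevel} applies to each level $n\ge3$, so the properties in Theorem~\ref{thmMain} are retained. Let $u$ be the transmitted codeword. We decode it in two steps.

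In the first step, we search $\cD$ for a plausible word $v^{(j)}$ for the outputs of each binary column $u^{(j)}$, and we take $v^{(j)}=0$ if there is none. Suppose that the noise in column $j$ is benign. By~\eqref{eqSymmetry}, $u^{(j)}$ is plausible for the outputs, and $v^{(j)}-u^{(j)}\in\cD$ is plausible for the noise. Hence $v^{(j)}\equiv u^{(j)}\pmod{\Phi_{\ell_i}}$ for all $i<r_0$. The noise arrays of different columns are independent. Since $\ell\to\infty$, the probability that at least $M/(6(k+1))$ of them are not benign is at most
\begin{equation}
2^M\big(2^{-\Omega(\ell)}\big)^{M/(6(k+1))}=2^{-\Omega(N)}.
\end{equation}
Outside this event, Proposition~\ref{propLevel} recovers $u_{[n_i]}$ for every $i<r_0$.

In the second step, we cancel these summands by applying the involution wherever their sum equals $1$. Let $n\triangleq N/3^{r_0}$. What remains is the channel output for $u_{\le n}$ under the same noise. By~\eqref{eqPeriod}, $u_{\le n}$ consists of $3^{r_0}$ repetitions of a word $\bar u$, which is a tail-biting codeword of the superposition of the levels dividing $n$. Estimate each of the $cn$ bits of $\bar u$ from its repetitions by maximum likelihood. Counting ties as errors, the error events are independent, and each has probability at most $\beta^{3^{r_0}}$. By~\eqref{eqR}, the expected number of errors is at most $\rho^*n/2$. By Hoeffding's inequality, there are fewer than $\rho^*n$ errors except with probability $2^{-\Omega(N)}$. Proposition~\ref{propSuper}, applied at length $n$, then recovers $\bar u$ and hence $u$.
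\end{IEEEproof}

\section{Concluding Remarks}\label{secConclusion}
Theorem~\ref{thmMain} gives explicit asymptotically good binary time-invariant convolutional codes for every $c\ge k+2$, and Theorem~\ref{thmCapacity} shows that their tail-biting versions can be designed to approach capacity. We have not optimized the constants. The relative distances are well below the Gilbert-type bounds, and the degrees of the polynomial running times grow with $k$ and $c$.

Three questions remain open. First, for $c=k+1$ we obtain only the order $N/\log N$. An asymptotically good double circulant code is equivalent to its dual and so has no light parity checks, whereas our inner codes create checks of weight $O(\log N)$. A different method therefore seems necessary in this case. Second, we bound the free distance but not the column distances, so our encoders are not known to be time-invariant tree codes. Third, Theorem~\ref{thmCapacity} concerns tail-biting blocks of length $cN$. We do not know how to decode a much longer convolutional codeword efficiently from a constant rate of random errors.

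\appendices
\section{Proof of Lemma~\ref{lemFold}}\label{appFold}
Let $D\triangleq X^N-1$. Every $v\in\F_2[X]^c$ has a unique expansion $v=\sum_{i\ge0}D^iv_i$ in which the entries of each $v_i$ have degree less than $N$. For $0\le j<N$,
\begin{equation}
X^{mN+j}=\sum_i\binom miD^iX^j.
\end{equation}
Each monomial of $v$ thus contributes at most one monomial to $v_i$, and so
\begin{equation}
\wt(v_i)\le\wt(v)\qquad\text{for all }i. \label{eqDigits}
\end{equation}
For $v=(v',v'')$, where $v'$ consists of the first $k$ entries, define the syndrome $\sigma(v)\triangleq v''-v'G$. This map is $\F_2[X]$-linear. Convolutional codewords are characterized by $\sigma(v)=0$, and tail-biting codewords by $\sigma(v)\equiv0\pmod D$.

Let $v$ be a nonzero convolutional codeword, and let $i$ be the least index with $v_i\ne0$. Dividing $\sigma(v)=0$ by $D^i$ and reducing modulo $D$ shows that $v_i$ is a tail-biting codeword. By~\eqref{eqDigits}, $\wt(v)\ge\dtb(G)$.

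Now suppose that $v+e$ is received with $\wt(e)<t$, so that $\sigma(e)$ is known. Once $e_0,\dots,e_{i-1}$ have been found, we compute
\begin{equation}
\sigma_i\triangleq D^{-i}\,\sigma\Big(e-\sum_{j<i}D^je_j\Big)\bmod D=\sigma(e_i)\bmod D.
\end{equation}
The word $(0,\sigma_i)$ is the sum of a tail-biting codeword and $e_i$, and $\wt(e_i)<t$ by~\eqref{eqDigits}. The tail-biting decoder therefore finds $e_i$. After at most $1+L/N$ rounds, $e$ is known.

\section{Decoding the Code of Lemma~\ref{lemOuter}}\label{appOuter}
We use rational interpolation in the manner of Welch and Berlekamp~\cite{WB86}, with the notation of the proof of Lemma~\ref{lemOuter}. Suppose that $(a+e,b+e')$ is received with $\wt(e)+\wt(e')<n/6$. From the received word we compute
\begin{equation}
\sigma_j\triangleq\varphi_{a+e}(Q_j)-(b_j+e'_j)=\varphi_e(Q_j)-e'_j,\qquad0\le j<n.
\end{equation}
Let $d\triangleq(n+1)/2<n$. No $Q_j$ equals $O$, so the conditions
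\begin{equation}
\mu(Q_j)=\sigma_j\lambda(Q_j),\qquad0\le j<n,
\end{equation}
are $n$ homogeneous linear equations on the $(n+1)$-dimensional space of pairs $(\lambda,\mu)\in L(dO)^2$. Compute a nonzero solution. We have $\lambda\ne0$, since otherwise $\mu$ would have $n>d$ zeros and would vanish too.

The function $\mu-\lambda\varphi_e$ has at most $d+2\wt(e)$ poles, counted with multiplicity. It vanishes at each of the $n-\wt(e')$ points $Q_j$ with $e'_j=0$. Since
\begin{equation}
2\wt(e)+\wt(e')<n/3\le n-d,
\end{equation}
it is identically zero. Let $\mathcal Q$ be the set of points of $E(\F)$ other than $O$, the $kn$ points $T_s+iP$ with $1\le s\le k$, and the zeros of $\lambda$. Then
\begin{equation}
\varphi_e(Q)=\mu(Q)/\lambda(Q)\qquad\text{for all }Q\in\mathcal Q, \label{eqRecover}
\end{equation}
and $|\mathcal Q|\ge q-kn-d>2kn$ because $q\ge3(k+1)n$. For nonzero $z$, the function $\varphi_z$ has at most $2kn$ zeros. Hence $e$ is the unique solution of the linear system~\eqref{eqRecover}. Solving it yields $e$, and therefore the codeword, in time $\mathrm{poly}(q)$.

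\section{Proof of Lemma~\ref{lemJoint}}\label{appJoint}
The random variable $-\log p(0|\tilde Y)$ is bounded and has mean $1-C<\theta$. There are $3^r$ values of $t$ in~\eqref{eqPlausible}, each at least $g=\ell/3^r$. By Hoeffding's inequality, $0$ is plausible for the noise array except with probability $2^{-\Omega(\ell)}$.

Next, fix a noise array $\tilde y$ and draw $B_0,\dots,B_{r-1}$ independently and uniformly. Define the \emph{type} of $w\in\cR_\ell^c$ to be the set $\{i<r:w\bmod\Phi_{\ell_i}\ne0\}$. Consider a type $S$ that contains an index less than $r_0$, and let $d_S\triangleq\sum_{i\in S}\deg\Phi_{\ell_i}$. Since $\deg\Phi_{\ell_i}=2\cdot3^{r-i-1}g$, the number $d_S$ is a multiple of $g$, and
\begin{equation}
3^{r-r_0}g\le d_S\le\sum_{i<r}\deg\Phi_{\ell_i}=\ell-g. \label{eqDS}
\end{equation}
Thus $t\triangleq g+d_S$ is one of the values in~\eqref{eqPlausible}.

Each entry of a word of type $S$ has degree less than $\ell$ and is a multiple of $\prod_{i<r,\,i\notin S}\Phi_{\ell_i}$. This product has degree $\ell-t$ and constant term $1$. The word is therefore determined by the first $t$ coefficients of its entries. The left side of~\eqref{eqPlausible} sums to $1$ over all choices of these coefficients, so at most $2^{c\theta t}$ words of type $S$ are plausible for $\tilde y$. By~\eqref{eqCollision} and independence, each of them lies in $\cD$ with probability at most $2^{-c\tau d_S}$. By~\eqref{eqDS} and~\eqref{eqR}, the probability that $\cD$ contains a plausible word of type $S$ is at most
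\begin{equation}
2^{c\theta(g+d_S)-c\tau d_S}\le2^{-c\,d_S\left(\tau-\theta(1+3^{r_0-r})\right)}=2^{-\Omega(\ell)}.
\end{equation}

There are at most $2^r$ types. Hence the probability that the noise array is not benign, averaged over the matrices, is $2^{-\Omega(\ell)}$. By Lemma~\ref{lemInner}, all $r$ matrices are good with probability at least $1/2$ when $N$ is large. Conditioning on this event at most doubles the average, so suitable matrices exist. There are $2^{O(\ell)}$ tuples of matrices, $2^{O(\ell)}$ noise arrays and $2^{O(\ell)}$ words. We can therefore compute the probability for every tuple of good matrices and select the best tuple in time $\mathrm{poly}(N)$.

\end{document}
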